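\documentclass[a4paper]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\loc}{\mathcal A^{\mathrm{loc}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Gapped ground states of long-range spin chains\\ are short-range entangled}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study gapped ground states of infinite spin chains with interactions of unbounded range. If the term on an interval $I$ has norm $O(|I|^{-\nu})$ with $\nu>2$, then every such state is obtained from a product state by a finite time evolution whose generator obeys the same bound. Neither the threshold $\nu>2$ nor the exponent of the generator can be improved. For two-body couplings we go below this threshold: the state is short-range entangled for $\nu>3/2$ with arbitrary couplings, and for all $\nu>1$ with pure power laws. Finally, for pure states, exponential clustering, short-range entanglement with exponential tails, and being a gapped ground state of an exponentially decaying interaction are equivalent.
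\end{abstract}

\section{Introduction}

De Roeck, Fraas and Carvalho \cite{DFC} proved that a gapped ground state $\psi$ of a finite-range spin chain is short-range entangled (SRE). This means that
\begin{equation}
\psi=\phi\circ\alpha,
\end{equation}
where $\phi$ is a product state and $\alpha$ is a finite time evolution, in their case with exponential tails. Here we remove the finite-range hypothesis, and we show that $\alpha$ can be chosen as local as the Hamiltonian. This matters even for short-range physics, because conjugation by $\alpha$ turns a finite-range Hamiltonian into one with many-body terms of every range.

We first recall what is known. For finite-range interactions, Hastings' area law \cite{Hastings} implies the split property \cite{Matsui13}, and its infinite-volume form \cite{Ukai} is the starting point of \cite{DFC}. Kuwahara and Saito \cite{KS} proved an area law for terms that involve boundedly many spins and decay faster than the inverse square of the distance. Infinite-volume versions are due to Ukai and to Liu, Yi, Zhou and Zou, see \cite{LYZZ}. For recent work on entanglement under collective long-range interactions, see \cite{KK}. Bounds on the amount of entanglement do not by themselves provide $\alpha$. Kapustin, Sopenko and Yang \cite{KSY} do construct a disentangler, with ancillas and superpolynomial tails, but they assume that the state is invertible. We are not aware of an earlier proof of the SRE property for general gapped interactions of unbounded range.

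The argument of \cite{DFC} needs fast decay in three places: in the area law, in a lemma of Sopenko \cite{Sopenko} that requires control of the Schmidt tails, and in an infinite product of automorphisms. We keep its overall plan, namely decay of mutual correlations, then a single cut, then global disentangling, but we prove each step differently.

First, the gap places the ground state projection in the $C^*$-algebra generated by a half-chain factor and its commutant. By Connes' theorem \cite{Connes}, this forces the split property. The mechanism is the one behind Connes' characterization of full factors. An earlier route from the gap to the split property through Connes' theory was proposed by Matsui \cite{Matsui08}. It relies on half-chain Haag duality, which we do not use. We then swap two copies of a half-chain and apply a spectral filter, in the spirit of \cite{HK,DS}. Together with a compactness argument, this gives uniform decay of mutual correlations. Second, we prove a version of Sopenko's lemma without any condition on Schmidt spectra. Third, we disentangle the state by a circuit whose gates become longer and weaker from layer to layer. A related multiscale scheme was used for automorphisms in \cite{RWW}.

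\section{Setup and Main Results}

We use the setting of \cite{DFC}. Each site $x\in\ZZ$ carries a Hilbert space $\cH_x$ of dimension at most $d<\infty$. We write $\cA$ for the quasi-local algebra, $\loc$ for the local observables, and $\cA_X$ for the subalgebra of a region $X$. We set $X_r=\{y:\dist(y,X)\le r\}$.

\subsection{Interactions}

An interaction is a family of self-adjoint $\Phi_I\in\cA_I$, indexed by finite intervals. Its \emph{tail} is
\[
f_\Phi(r)=\sup_x\sum_{I\ni x,\ |I|\ge r}\norm{\Phi_I},\qquad r\ge0 .
\]
We call $\Phi$ \emph{summable} if $f_\Phi$ is finite and tends to zero, and \emph{Dini} if moreover $\sum_{k\ge0}f_\Phi(2^k)<\infty$. If $\norm{\Phi_I}\le C|I|^{-\nu}$ with $\nu>2$, then $f_\Phi(r)=O(r^{2-\nu})$, so $\Phi$ is Dini. We call $\Phi$ \emph{exponentially quasi-local} if $\norm{\Phi_I}\le Ce^{-c|I|}$ for some $c>0$.

A \emph{pair interaction of exponent $\nu>1$} is the sum of a bounded finite-range interaction and finitely many expressions
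\begin{equation}\label{eq:pair}
\sum_{x<y}J_{xy}\,a_xb_y,\qquad |J_{xy}|\le C|x-y|^{-\nu},
\end{equation}
where $J_{xy}\in\RR$ and $a_x,b_x\in\cA_x$ are self-adjoint contractions. The term $J_{xy}a_xb_y$ is assigned to $[x,y]$. Every two-body interaction with this decay has this form. For $\nu\le2$ it need not be summable.

\subsection{Derivations and LGAs}

For $A\in\loc$ we put $\delta_\Phi(A)=\sum_I i[\Phi_I,A]$. Let $\Xi(t)$, $t\in[0,1]$, be interactions that are summable uniformly in $t$, with each $\Xi_I(t)$ continuous in $t$. The equation
\begin{equation}\label{eq:heis}
\tfrac{d}{dt}\alpha_t(A)=\alpha_t(\delta_{\Xi(t)}(A)),\qquad \alpha_0(A)=A,\qquad A\in\loc,
\end{equation}
has a unique solution among $*$-endomorphisms of $\cA$, and this solution consists of automorphisms (Appendix~\ref{app:LR}). We call $\alpha=\alpha_1$ a \emph{locally generated automorphism} (LGA) with generator $\Xi$. Bounds on a generator are always uniform in $t$.

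\subsection{States}

A state is \emph{SRE} if it equals $\phi\circ\alpha$ for a pure product state $\phi$ and an LGA $\alpha$. The notion in \cite{DFC} is the case of an exponentially quasi-local generator. A \emph{gapped ground state} of $\Phi$, with gap $\gamma>0$, is a state $\psi$ such that\footnote{In \cite{DFC} this is required only when $\psi(A)=0$, which is equivalent. Indeed, that condition makes $\chi=\psi\circ\delta_\Phi$ vanish on products of two centred observables. Hence $\chi$ is tracial, and $\chi(1)=0$ gives $\chi=0$.}
\begin{equation}\label{eq:gap}
-i\psi(A^*\delta_\Phi(A))\ge\gamma\big(\psi(A^*A)-|\psi(A)|^2\big),\qquad A\in\loc .
\end{equation}

The \emph{Bures distance} $b(\omega,\omega')$ is the infimum of $\norm{\xi-\xi'}$ over vectors that represent $\omega,\omega'$ in a common representation. For a finite interval $J$, let $J^-$ and $J^+$ be the half-lines to its left and right. We measure \emph{mutual correlations} by
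\[
\mu(\omega,J)=b\big(\omega|_{J^c},\ \omega|_{J^-}\otimes\omega|_{J^+}\big),\qquad
\mu_\omega(\ell)=\sup_{|J|\ge\ell}\mu(\omega,J).
\]

\subsection{Main results}

\begin{theorem}\label{thm:main}
Every gapped ground state of a Dini interaction $\Phi$ is SRE. The product state can be prescribed, and there is a single generator $\Xi$ with the following properties.
\begin{enumerate}
\item For every $\nu>2$ such that $f_\Phi(r)=O(r^{2-\nu})$, we have $\norm{\Xi_I(t)}=O(|I|^{-\nu})$. This applies in particular if $\norm{\Phi_I}=O(|I|^{-\nu})$.
\item If $\Phi$ is exponentially quasi-local, then so is $\Xi$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:sharp}
For every $\nu\ge2$ there is an interaction with $\norm{\Phi_I}=O(|I|^{-\nu})$ and a gapped ground state $\psi$ of it, with the following property. If $\nu=2$, then $\psi$ is not SRE. If $\nu>2$, then no generator for $\psi$ satisfies $\norm{\Xi_I(t)}=O(|I|^{-\nu'})$ with $\nu'>\nu$.
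\end{proposition}

The example for $\nu=2$ lets many terms act on the same two spins. When the coupling between two spins itself decays, we can go further.

\begin{theorem}\label{thm:pair}
Let $\Phi$ be a pair interaction of exponent $\nu>1$. Suppose that there is $\vartheta>0$ such that, in each sum \eqref{eq:pair}, the trace norm satisfies
\begin{equation}\label{eq:trace}
\big\lVert(J_{xy})_{x\in X,\,y\in Y}\big\rVert_1\le CR^{-\vartheta}
\end{equation}
for all intervals $X<Y$ of length $R$ at distance at least $R$. Then every gapped ground state of $\Phi$ is SRE, with $\norm{\Xi_I(t)}=O(|I|^{-2-c})$ for some $c>0$. Condition \eqref{eq:trace} holds for arbitrary couplings if $\nu>3/2$, and for $J_{xy}=g|x-y|^{-\nu}$ with any $\nu>1$.
\end{theorem}

In the exponential case no Hamiltonian is needed.

\begin{theorem}\label{thm:equiv}
For a pure state $\psi$ the following are equivalent.
\begin{enumerate}
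\item[(a)] $\psi$ is a gapped ground state of an exponentially quasi-local interaction.
\item[(b)] There are $K,k>0$ such that $|\psi(AB)-\psi(A)\psi(B)|\le Ke^{-k\ell}\norm A\norm B$ for all finite intervals $I$, all $\ell\ge0$, and all $A\in\cA_I$, $B\in\cA_{(I_\ell)^c}$.
\item[(c)] $\mu_\psi(\ell)$ decays exponentially.
\item[(d)] $\psi$ is SRE with an exponentially quasi-local generator.
\end{enumerate}
\end{theorem}

We add three comments.
\begin{enumerate}
\item Since $\Xi$ does not depend on $\nu$, Theorem~\ref{thm:main} also covers superpolynomial decay. Thus gapped ground states of almost local Hamiltonians are SRE in the sense of \cite{KSY}, without ancillas.
\item Theorem~\ref{thm:pair} includes the long-range Ising and XXZ chains with any $\nu>1$, in any gapped phase. For $\nu\le1$ their interaction energy per site is unbounded.
\item Two cases remain open. For summable interactions that are not Dini, we prove $\mu_\psi(\ell)\to0$ but not the SRE property. For $1<\nu\le3/2$ we do not treat couplings that violate \eqref{eq:trace}. Also, our use of compactness makes the constants in Theorems~\ref{thm:main} and~\ref{thm:pair} non-explicit.
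\end{enumerate}

Theorems~\ref{thm:main}, \ref{thm:pair} and~\ref{thm:equiv} are deduced in Section~\ref{sec:conclusion}. Proposition~\ref{prop:sharp} is proved in Appendix~\ref{app:sharp}.

\section{Preliminaries and notation}

Constants $C<\infty$ and $c>0$ may change from line to line. They never depend on positions, lengths or times. We identify $\cA$ with its image in the GNS representation $(\cH,\Omega)$ of the state at hand. For a pure state and a finite set $Z$, we have $\cH=\cH_Z\otimes\cH_{Z^c}$, with $\cA_{Z^c}$ irreducible on the second factor. The \emph{cut at $x$} lies between $x$ and $x+1$, and an interval \emph{crosses} it if it contains both sites. We write $\EE_Z$ for the normalized partial trace onto $\cA_Z$. It is a contraction, and averaging over unitaries gives
\begin{equation}\label{eq:cond}
\norm{A-\EE_ZA}\le\sup\{\norm{[A,B]}:B\in\cA_{Z^c}\text{ unitary}\}.
\end{equation}

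\subsection{Bures distance}

We use the following facts \cite{Bures,Uhlmann}. The function $b$ is a metric with $b^2\le\norm{\omega-\omega'}\le2b$. It is subadditive under tensor products, and it does not increase under restriction or composition with an automorphism.

Let $\omega,\omega'$ be given by density matrices $\rho,\rho'$ in an irreducible representation on $\cK$. Then $b^2=2-2\sqrt{\mathsf F}$, where $\mathsf F=\norm{\sqrt\rho\sqrt{\rho'}}_1^2$ is the fidelity, and there are purifications at distance $b$. Given purifications $\xi\in\cK\otimes\mathcal L$ and $\xi'\in\cK\otimes\mathcal L'$, \emph{Uhlmann's theorem} provides an isometry $W:\mathcal L\to\mathcal L'$ with $\langle\xi',W\xi\rangle=\sqrt{\mathsf F}$, that is, $\norm{W\xi-\xi'}=b$. We need it in two cases: $\mathcal L=\mathcal L'$ is finite-dimensional, or $\xi$ has finite Schmidt rank and $\dim\mathcal L'=\infty$.

It follows that $\mu(\omega,J)$ decreases as $J$ grows, and that
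\begin{align}
|\mu(\omega,J)-\mu(\omega',J)|&\le3b(\omega,\omega'),\label{eq:M1}\\
b\big(\omega|_{I\cup(I_\ell)^c},\ \omega|_I\otimes\omega|_{(I_\ell)^c}\big)&\le3\mu_\omega(\ell)
&&\text{for finite intervals $I$ and integers $\ell\ge1$},\label{eq:M2}\\
\mu_{\omega\circ\beta}(\ell+2r)&\le\mu_\omega(\ell)
&&\text{if $\beta(\cA_X)\subset\cA_{X_r}$ for all $X$}.\label{eq:M3}
\end{align}
For \eqref{eq:M2}, factor off the left half-line, then the right one, and then recombine the two half-lines. Each step costs $\mu_\omega(\ell)$.

\subsection{Split states}

A pure state $\omega$ is \emph{split} if $\cA_{\le x}''$ is a type I factor. This does not depend on $x$. In that case $\cH=\cH_{\le x}\otimes\cH_{>x}$, and each half-chain algebra acts irreducibly on its own factor. We write $\lambda_x(\omega)$ for the largest Schmidt eigenvalue of $\Omega$ at this cut.

\begin{lemma}\label{lem:lambda}
Let $\omega$ be pure. If $\mu_\omega(\ell)\to0$, then $\omega$ is split. If $\omega$ is split and $\mu(\omega,J)\le1/2$, then $\lambda_x(\omega)\ge\frac14d^{-2|J|}$ for $x\in J$.
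\end{lemma}

\begin{proof}
The first claim is proved as in \cite{DFC}. The factor states $\omega$ and $\omega|_{\le0}\otimes\omega|_{>0}$ agree asymptotically at infinity, so they are quasi-equivalent \cite[Corollary 2.6.11]{BR1}. Hence both half-chain factors are of type I.

For the second claim, the support projection of the density matrix on $J^c$ has rank at most $d^{|J|}$. Its weight in $\omega|_{J^-}\otimes\omega|_{J^+}$ is at least $(1-\frac12)^2$. So the density matrix on $J^-$ has an eigenvalue of size at least $\frac14d^{-|J|}$. Adding at most $|J|$ sites divides the largest eigenvalue by at most $d^{|J|}$.
\end{proof}

\subsection{Dynamics and locality}

Fix $r_0\ge2$. Let $S_I=I$ if $|I|\le r_0$, and let $S_I$ consist of the two endpoints of $I$ otherwise. We call $\Phi$ \emph{few-body} if, for some $r_0$ and some $\eta>0$,
\[
\Phi_I\in\cA_{S_I},\qquad \sup_x\sum_{I:\,S_I\ni x}|I|^\eta\norm{\Phi_I}\le C .
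\]
Pair interactions are few-body. An interaction is \emph{admissible} if it is summable or few-body.

For admissible $\Phi$, the closure of $\delta_\Phi$ generates a group of automorphisms $\tau_t$, which is the limit of the finite-volume dynamics \cite[Theorems 6.2.4 and 6.2.6]{BR2}. In particular $\loc$ is a core. So \eqref{eq:gap} says that the GNS Hamiltonian satisfies $H\Omega=0$ and $H\ge\gamma(1-\kb\Omega\Omega)$. Such a state is pure, because $e^{itH}\in\cA''$ \cite[Proposition 5.3.19]{BR2} and hence $\kb\Omega\Omega\in\cA''$.

A \emph{regular majorant} of a summable interaction is a positive nonincreasing function $F\ge f_\Phi$ that tends to zero and satisfies $F(r/m)\le Cm^qF(r)$, for some $q$ and all integers $m\ge1$. If $f_\Phi(r)=O(r^{2-\nu})$, we can take $F(r)=C(1+r)^{2-\nu}$. For any summable $\Phi\neq0$ we can take $q=2$ and
\[
F(r)=\sum_{n\ge1}n^{-2}f_\Phi(r/n).
\]
If $\Phi$ is Dini, then $\sum_kf_\Phi(2^k/n)\le C(1+\log n)$, so this choice satisfies $\sum_kF(2^k)<\infty$.

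\begin{lemma}\label{lem:LR}
Let $Y$ be a finite interval, $A\in\cA_Y$ and $B\in\cA_{(Y_r)^c}$. Then $\norm{[\tau_t(A),B]}\le\Lambda(t,r)\norm A\norm B$, where
\begin{enumerate}
\item $\Lambda=C(1+|t|)^{q+1}F(r)$ if $\Phi$ has the regular majorant $F$;
\item $\Lambda=Ce^{v|t|-cr}$ if $\Phi$ is exponentially quasi-local;
\item $\Lambda=C|Y|e^{v|t|}(1+r)^{-\eta}$ if $\Phi$ is few-body.
\end{enumerate}
Here $C,c,v$ depend only on the constants in the respective hypothesis. Items 1 and 2 also hold, with $t=1$, for an LGA and its inverse, under the same hypothesis on the generator.
\end{lemma}

The proof is in Appendix~\ref{app:LR}.

\section{Decay of mutual correlations}\label{sec:mutual}

In Sections~\ref{sec:split} and~\ref{sec:swap}, $\psi$ is a gapped ground state of an admissible $\Phi$ that has a \emph{bounded cut} at $0$. By this we mean that
\[
V=\sum_{I\ni0,1}\Phi_I
\]
converges absolutely. This is automatic for summable interactions.

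\subsection{Split property}\label{sec:split}

We use two results on von Neumann algebras.
\begin{itemize}
\item (Borchers--Arveson \cite[Theorem 3.2.46]{BR1}.) Suppose $H_0$ is bounded below and $e^{itH_0}Me^{-itH_0}=M$ for all $t$. Then these automorphisms of $M$ are implemented by a strongly continuous unitary group in $M$.
\item (Connes \cite{Connes}, Effros--Lance \cite{EL}.) A factor $M$ on a separable Hilbert space that is generated by an increasing sequence of matrix algebras is semidiscrete. Equivalently, $A\otimes B\mapsto AB$ extends to an isomorphism from $M\otimes_{\min}M'$ onto $C^*(M,M')$.
\end{itemize}

\begin{theorem}\label{thm:split}
The state $\psi$ is split, and $H-V=h_-\otimes1+1\otimes h_+$ on $\cH_{\le0}\otimes\cH_{>0}$, with self-adjoint $h_\pm$.
\end{theorem}

\begin{proof}
Put $M=\cA_{\le0}''$ and $\mathcal C=C^*(M,M')$. Since $\psi$ is pure, $M$ is a factor. Since $\cA_{>0}\subset M'$, we have $\cA\subset\mathcal C$.

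The operator $H_0=H-V$ is bounded below. It implements the dynamics of the interaction with the crossing terms deleted, and this dynamics preserves $\cA_{\le0}$. So there is a group $e^{ith_-}\in M$ that acts on $M$ as $e^{itH_0}$ does. In particular the two groups commute, and $e^{ith_+}:=e^{-ith_-}e^{itH_0}$ is a group in $M'$.

Both $h_-$ and $h_+$ are bounded below. Indeed, nonzero projections in the factors $M$ and $M'$ have a nonzero product. If one of $h_\pm$ were unbounded below, a product of spectral projections would therefore make $H_0$ unbounded below.

Hence $e^{-H_0}=e^{-h_-}e^{-h_+}\in\mathcal C$. For large $z>0$, continuous functional calculus gives $(H_0+z)^{-1}\in\mathcal C$. As $V\in\mathcal C$, the Neumann series gives $(H+z)^{-1}\in\mathcal C$. The gap now implies $\kb\Omega\Omega\in\mathcal C$.

By semidiscreteness, $M\otimes_{\min}M'$ contains a projection $e\ne0$ with $e(M\otimes_{\min}M')e=\mathbb Ce$. This identity passes to the weak closure on $\cH\otimes\cH$. Thus the factor $M\,\overline\otimes\,M'$ has a minimal projection, and so $M$ is of type I. The formula for $H-V$ follows because $h_-$ and $h_+$ are affiliated with $M$ and $M'$.
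\end{proof}

\subsection{Swapping half-chains}\label{sec:swap}

Take two copies of the chain, with $\Psi=\Omega\otimes\Omega$ and $H_2=H\otimes1+1\otimes H$. We use the notation $\tau_t$ and $\EE_J$ also for the doubled chain. Let $\Sigma$ exchange the two copies of $\cH_{>0}$, and put
\[
\Psi'=\Sigma\Psi,\qquad H'=\Sigma H_2\Sigma,\qquad p=\langle\Psi',\Psi\rangle .
\]
The number $p$ is the sum of the squared Schmidt eigenvalues of $\Omega$, so $p\ge\lambda_0(\psi)^2>0$. The operators $H_2$ and $H'$ have gap $\gamma$ above $\Psi$ and $\Psi'$, respectively. By Theorem~\ref{thm:split},
\[
H'=H_2+\tilde V,\qquad \tilde V=\Sigma V_2\Sigma-V_2,\qquad V_2=V\otimes1+1\otimes V .
\]
Each crossing term $\Phi_I$ contributes to $\tilde V$ an observable on $I$ of norm at most $4\norm{\Phi_I}$.

The cocycle $u_t=e^{itH'}e^{-itH_2}$ solves $\dot u_t=iu_t\tau_t(\tilde V)$, so it lies in $\cA\otimes\cA$. Differentiating $u_tBu_t^*$ and using \eqref{eq:cond}, we get
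\begin{equation}\label{eq:cocycle}
\norm{u_t-\EE_Ju_t}\le|t|\sup_{|t'|\le|t|}\sup_B\norm{[\tau_{t'}(\tilde V),B]},
\end{equation}
where $B$ ranges over unitaries supported in $J^c$.

\begin{lemma}\label{lem:swap}
Let $w\in L^1(\RR)$ be real, with $\hat w(E)=\int w(t)e^{itE}dt$ and $\hat w(0)=1$. Put $\kappa=\sup_{E\ge\gamma}|\hat w(E)|$ and $K=\int w(t)u_t\,dt$. Then $\norm{K\Psi-p\Psi'}\le\kappa$, and for every finite interval $J\ni0$,
\[
\mu(\psi,J)\le\frac2p\big(\kappa+\norm{K-\EE_JK}\big).
\]
\end{lemma}

\begin{proof}
We have $K\Psi=\hat w(H')\Psi$ and $K^*\Psi'=\hat w(H_2)\Psi'$. These vectors are within $\kappa$ of $p\Psi'$ and $p\Psi$, respectively.

Write $\EE_JK=UP$, with $U$ unitary, $P\ge0$, and both supported in $J$. Put $\xi=U^*\Psi'$ and $\varepsilon=\kappa+\norm{K-\EE_JK}$. Then $\norm{P\Psi-p\xi}\le\varepsilon$ and $\norm{P\xi-p\Psi}\le\varepsilon$. Subtracting gives $\norm{(P+p)(\Psi-\xi)}\le2\varepsilon$. Hence $\norm{U\Psi-\Psi'}\le2\varepsilon/p$.

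On the first copy of $\cA_{J^c}$, the vector $U\Psi$ represents $\psi|_{J^c}$, while $\Psi'$ represents $\psi|_{J^-}\otimes\psi|_{J^+}$. This proves the bound.
\end{proof}

We use two choices of $w$. The first is a real even Schwartz function $w_0$ with $\hat w_0$ supported in $(-\gamma,\gamma)$, for which $\kappa=0$. The second is the Gaussian density of variance $v^{-2}\log(1/\varepsilon)$, where $0<\varepsilon<1$. It has $\kappa=\varepsilon^{\gamma^2/2v^2}$ and $\int w(t)e^{v|t|}dt\le2\varepsilon^{-1/2}$. So, for $D\ge1$,
\begin{equation}\label{eq:gauss}
\norm{u_t-\EE_Ju_t}\le De^{v|t|}\varepsilon\ \text{ for all }t
\quad\Longrightarrow\quad \mu(\psi,J)\le6D\varepsilon^c/p,
\end{equation}
where $c>0$ depends only on $\gamma$ and $v$.

\subsection{Uniformity in the cut}

\begin{proposition}\label{prop:uniform}
Consider a family of pairs $(\Phi,\psi)$, where $\psi$ is a gapped ground state of $\Phi$, with common $\gamma$ and $d$. Assume one of the following.
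\begin{enumerate}
\item All tails $f_\Phi$ are bounded by one bounded function that tends to zero.
\item All $\Phi$ are few-body with common constants, and the nonzero terms that cross the cut at $0$ have uniformly bounded length.
\end{enumerate}
Then $p$ is bounded away from zero on the family.
\end{proposition}

\begin{proof}
Tensor each site with an ancilla, in the ground state of an on-site term with gap $\gamma$, so that all sites have dimension $d!$. This preserves the hypotheses and the value of $p$, and all pairs now live on the same algebra.

Take any sequence $(\Phi^n,\psi_n)$ in the family. Along a subsequence, $\Phi^n_I\to\Phi_I$ for every $I$, and $\psi_n\to\psi$ weak-$*$. The limit $\Phi$ obeys the same bounds. Since the tails are uniformly small, $\tilde V_n\to\tilde V$ and $\delta_{\Phi^n}(A)\to\delta_\Phi(A)$ in norm, for $A\in\loc$. Thus \eqref{eq:gap} passes to the limit. By Theorem~\ref{thm:split}, the limit state is split, so it has $p>0$.

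As $\loc$ is a core, the Trotter--Kato theorem \cite[Theorem 3.1.28]{BR1} gives $\tau^n_t(A)\to\tau_t(A)$ for all $A\in\cA$. By the Dyson series and dominated convergence, the operators $K_n$ built with $w_0$ converge in norm to $K$. Lemma~\ref{lem:swap} with $\kappa=0$ gives
\[
p_n^2=(\psi_n\otimes\psi_n)(K_n^*K_n)\longrightarrow(\psi\otimes\psi)(K^*K)=p^2>0 .
\]
So no sequence in the family has $p_n\to0$.
\end{proof}

\subsection{Summable interactions}

\begin{theorem}\label{thm:mu}
Let $\psi$ be a gapped ground state of a summable $\Phi$ with regular majorant $F$. Then $\mu_\psi(\ell)\le CF(\ell)$. If $\Phi$ is exponentially quasi-local, then $\mu_\psi(\ell)\le Ce^{-c\ell}$.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:uniform}, applied to the translates of $(\Phi,\psi)$, gives $p\ge c$ at every cut. Let $|J|\ge\ell\ge8$ and $r=\lfloor\ell/4\rfloor$. After a translation, $J\supset(-2r,2r]$.

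The crossing terms with $|I|\le r$ contribute to $\tilde V$ an observable on $(-r,r]$ of norm at most $4f_\Phi(0)$. The other terms contribute at most $4f_\Phi(r)$ in norm. By \eqref{eq:cocycle} and Lemma~\ref{lem:LR},
\[
\norm{u_t-\EE_Ju_t}\le C|t|\big(\Lambda(t,r)+f_\Phi(r)\big).
\]
Lemma~\ref{lem:swap} with $w_0$ now gives $\mu(\psi,J)\le CF(r)\le CF(\ell)$. In the exponential case, use \eqref{eq:gauss} with $\varepsilon=e^{-cr}$.
\end{proof}

\subsection{Pair interactions}

For $\nu\le2$ the interaction across a cut can be infinite. We remove its long terms by adding a \emph{positive} perturbation with small ground state expectation. The perturbation need not be small in norm.

\begin{lemma}\label{lem:decouple}
Let $\psi$ be a gapped ground state of $\Phi$ as in Theorem~\ref{thm:pair}. For every $z\in\ZZ$ and every sufficiently large $R_0=2^{k_0}$, there is a few-body interaction $\hat\Phi$ with a gapped ground state $\hat\psi$, of gap $\gamma/2$, such that
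\begin{enumerate}
\item the few-body constants of $\hat\Phi$ do not depend on $z$ or $R_0$;
\item all nonzero terms of $\hat\Phi$ that cross the cut at $z$ are supported in $(z-R_0,z+R_0]$;
\item $b(\hat\psi,\psi)\le CR_0^{-\vartheta/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $z=0$. Put $\bar a_x=a_x-\psi(a_x)$ and $\bar b_y=b_y-\psi(b_y)$. For $A=\sum_xu(x)\bar a_x$, with $u$ real and finitely supported, the gap gives
\begin{equation}\label{eq:fluct}
\gamma\psi(A^2)\le\tfrac12\sum_I\psi([A,[\Phi_I,A]])
\le2\sum_I\norm{\Phi_I}\Big(\sum_{x\in S_I}|u(x)|\Big)^2\le C\norm u_2^2 .
\end{equation}
The same bound holds with $\bar b$ in place of $\bar a$.

For $R=2^k$, the pairs $x\le0<y$ with $\max(1-x,y)\in(R,2R]$ form three squares $X\times Y$. In each of them, $X$ and $Y$ have length $R$ and distance at least $R$. Fix one square and one sum \eqref{eq:pair}. Let $J=\sum_js_ju_jv_j^T$ be a real singular value decomposition of the corresponding matrix. Define
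\[
A_j=\sum_{x\in X}u_j(x)\bar a_x,\qquad B_j=\sum_{y\in Y}v_j(y)\bar b_y,\qquad
W=\tfrac12\sum_js_j(A_j-B_j)^2\ge0 .
\]
By \eqref{eq:fluct} and \eqref{eq:trace}, $\psi(W)\le CR^{-\vartheta}$. Expanding the squares gives
\[
W=-\sum_{x,y}J_{xy}\bar a_x\bar b_y
+\tfrac12\sum_{x,x'}\big(\sqrt{JJ^T}\big)_{xx'}\bar a_x\bar a_{x'}
+\tfrac12\sum_{y,y'}\big(\sqrt{J^TJ}\big)_{yy'}\bar b_y\bar b_{y'} .
\]
Up to on-site terms, the first sum cancels the couplings in this square. The other two sums do not cross the cut.

A row of $\sqrt{JJ^T}$ has the same Euclidean norm as the corresponding row of $J$, which is at most $CR^{1/2-\nu}$. Its $\ell^1$ norm is therefore at most $CR^{1-\nu}$. The same holds for $\sqrt{J^TJ}$. So, up to a constant, $W$ consists of one- and two-site terms of length at most $4R$, with total norm at most $CR^{1-\nu}$ at each site.

Let $W_k$ be the sum of these operators over the three squares and the finitely many sums \eqref{eq:pair}. Then $\hat\Phi=\Phi+\sum_{k\ge k_0}W_k$ satisfies item 2, and it satisfies item 1 with $\eta=(\nu-1)/2$.

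Put $H_n=H+\sum_{k=k_0}^nW_k$. We have $H_n\ge H$ and $\langle\Omega,H_n\Omega\rangle\le\varepsilon:=CR_0^{-\vartheta}$. For large $R_0$ we have $\varepsilon\le\gamma/2$. By the min--max principle, $H_n$ has a simple lowest eigenvalue in $[0,\varepsilon]$, and the rest of its spectrum lies in $[\gamma,\infty)$. Its ground vector $\Omega_n$ satisfies
\[
\gamma\big(1-|\langle\Omega,\Omega_n\rangle|^2\big)\le\langle\Omega_n,H\Omega_n\rangle\le\varepsilon .
\]
Let $\hat\psi$ be a weak-$*$ limit point of the vector states of the $\Omega_n$. The derivations converge on $\loc$, so $\hat\psi$ satisfies \eqref{eq:gap} for $\hat\Phi$ with gap $\gamma/2$. Also $\norm{\hat\psi-\psi}\le2\sqrt{\varepsilon/\gamma}$, which gives item 3.
\end{proof}

\begin{theorem}\label{thm:mupair}
Under the hypotheses of Theorem~\ref{thm:pair}, every gapped ground state satisfies $\mu_\psi(\ell)\le C\ell^{-c}$.
\end{theorem}

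\begin{proof}
The pair $(\hat\Phi,\hat\psi)$ has a bounded cut at $z$. Let $\hat p$ be its value of $p$ at that cut. Its $\tilde V$ has norm at most $CR_0$ and is supported on $2R_0$ sites. Let $J\supset(z-R_0-r,z+R_0+r]$ with $r\ge1$. Then \eqref{eq:cocycle} and Lemma~\ref{lem:LR} give $\norm{u_t-\EE_Ju_t}\le CR_0^2e^{v|t|}(1+r)^{-\eta}$, after increasing $v$. By \eqref{eq:gauss} and \eqref{eq:M1},
\begin{equation}\label{eq:boot}
\mu(\psi,J)\le CR_0^{-\vartheta/4}+CR_0^2\,r^{-c_1}/\hat p ,
\end{equation}
where $C$ and $c_1>0$ do not depend on $R_0$ or $z$.

First fix $R_0$ so that the first term is at most $1/8$. Proposition~\ref{prop:uniform}, applied to the pairs $(\hat\Phi,\hat\psi)$ translated to the origin, bounds $\hat p$ from below uniformly in $z$. Hence $\mu_\psi(\ell_0)\le1/4$ for some integer $\ell_0$.

For all sufficiently large $R_0$, \eqref{eq:M1} then gives $\mu_{\hat\psi}(\ell_0)\le1/2$. The state $\hat\psi$ is split by Theorem~\ref{thm:split}. So Lemma~\ref{lem:lambda} yields $\hat p\ge\frac1{16}d^{-4\ell_0}$, now uniformly in $R_0$ as well. Taking $R_0$ comparable to $r^{c_1/4}$ in \eqref{eq:boot} finishes the proof.
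\end{proof}

\section{Cutting states}

In this section $\omega$ is a pure state with GNS vector $\Omega$, and $\ell\ge1$ is an integer. No Hamiltonian is involved. The first lemma replaces a local unitary that moves $\Omega$ only slightly by one that is close to the identity in norm. It plays the role of \cite[Lemma D.1]{Sopenko}.

\begin{lemma}\label{lem:gate}
Let $I$ be a finite interval. Let $U\in\cA_I$ be unitary, with $\omega(U)=\cos\theta$ and $0\le\theta\le\pi/2$. There is a self-adjoint $G\in\cA_{I_\ell}$ such that
\[
\norm G\le\theta,\qquad \norm{e^{iG}\Omega-U\Omega}\le30\mu_\omega(\ell).
\]
\end{lemma}

\begin{proof}
If $\theta=0$, take $G=0$. Otherwise put $B=I_\ell\setminus I$ and $D=(I_\ell)^c$. Choose purifications $\xi\in\cH_I\otimes\cK_1$ of $\omega|_I$ and $\zeta\in\cK_2\otimes\cH_D$ of $\omega|_D$, with $\dim\cK_2=\infty$. By \eqref{eq:M2} and Uhlmann's theorem, there is an isometry $W:\cH_B\to\cK_1\otimes\cK_2$ with
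\[
\norm{W\Omega-\xi\otimes\zeta}\le3\mu_\omega(\ell).
\]

Let $T=(U-\cos\theta)/\sin\theta\in\cA_I$. Then $T\xi$ is a unit vector orthogonal to $\xi$. Define a self-adjoint operator $g$ on $\cH_I\otimes\cK_1$, of norm $\theta$, by
\[
ig=\theta\big(\kb{T\xi}{\xi}-\kb{\xi}{T\xi}\big).
\]
Set $G=W^*gW$. This operator acts on $\cH_I\otimes\cH_B$ and has norm at most $\theta$.

The path $Y_t=\cos(t\theta)+\sin(t\theta)T$, $t\in[0,1]$, joins $1$ to $U$ and satisfies $(\dot Y_t-igY_t)\xi=0$. Since $\norm T\le2/\sin\theta$, we have $\norm{Y_t}\le3$ and $\norm{\dot Y_t}\le3\pi/2$. As $W$ commutes with $\cA_I$ and $W^*W=1$,
\[
(\dot Y_t-iGY_t)\Omega=W^*(\dot Y_t-igY_t)(W\Omega-\xi\otimes\zeta).
\]
The norm of this vector is at most $3\pi\cdot3\mu_\omega(\ell)$. It remains to integrate the derivative of $e^{-itG}Y_t\Omega$ over $[0,1]$.
\end{proof}

For split $\omega$ we define the \emph{defect} $e_x(\omega)=\sqrt{1-\lambda_x(\omega)}$. It equals the distance from $\Omega$ to the set of (unnormalized) product vectors across the cut at $x$.

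\begin{proposition}\label{prop:cut}
Let $\omega$ be split and $x\in\ZZ$. Put $m=\mu_\omega(\ell)/\sqrt{\lambda_x(\omega)}$. There is a self-adjoint $G\in\cA_{(x-2\ell,x+2\ell]}$ with
\[
\norm G\le\tfrac\pi2\big(e_x(\omega)+3m\big),
\]
such that the state given by $e^{iG}\Omega$ has defect at most $33m$ at $x$.
\end{proposition}

\begin{proof}
Let $v_-\otimes v_+$ be a leading Schmidt pair of $\Omega$ at $x$. We denote the corresponding half-chain states also by $v_\pm$. Put $L=(-\infty,x-\ell]$ and $R=(x+\ell,\infty)$.

The restriction of $\omega$ to $(-\infty,x]\cup R$ and the state $\omega|_{\le x}\otimes\omega|_R$ have purifications at distance at most $\mu_\omega(\ell)$. Apply $\kb{v_-}{v_-}$ to both. The resulting vectors both have norm $\sqrt{\lambda_x(\omega)}$. After normalization, they represent $v_+|_R$ and $\omega|_R$ on $\cA_R$. Hence $b(v_+|_R,\omega|_R)\le m$. In the same way, $b(v_-|_L,\omega|_L)\le m$. Therefore
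\[
b\big(\omega|_{L\cup R},\ v_-|_L\otimes v_+|_R\big)\le\mu_\omega(\ell)+2m\le3m .
\]

Uhlmann's theorem gives a unitary $U\in\cA_{(x-\ell,x+\ell]}$ with $\norm{U\Omega-v_-\otimes v_+}\le3m$. Multiply $U$ and $v_-$ by a common phase, so that $\omega(U)=\cos\theta\ge0$. Then
\[
\tfrac2\pi\theta\le\sin\theta=\dist(U\Omega,\mathbb C\Omega)\le e_x(\omega)+3m .
\]
Lemma~\ref{lem:gate} provides $G$, and $\norm{e^{iG}\Omega-v_-\otimes v_+}\le33m$.
\end{proof}

\section{Global disentangling}

We now show that decay of mutual correlations alone implies the SRE property, at the same rate.

\begin{theorem}\label{thm:global}
Let $\psi$ be a pure state with $\sum_k\mu_\psi(2^k)<\infty$, and let $\phi$ be any pure product state. Then $\psi=\phi\circ\alpha$ for an LGA $\alpha$. The terms of its generator are uniformly bounded, and for all sufficiently long $I$ they satisfy
\begin{equation}\label{eq:generator}
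\norm{\Xi_I(t)}\le C|I|^{-2}\mu_\psi(c|I|).
\end{equation}
\end{theorem}

By Lemma~\ref{lem:lambda}, $\psi$ is split and there is $\lambda_*\in(0,\frac12]$ with $\lambda_x(\psi)\ge\lambda_*$ for all $x$. Put
\[
\ell_k=32^k\ell_0,\qquad \epsilon_0=1,\qquad \epsilon_k=33\lambda_*^{-1/2}\mu_\psi(\ell_{k-1})\quad(k\ge1),
\]
where the integer $\ell_0$ is so large that $\epsilon_1\le1/4$. The sequence $(\epsilon_k)$ is nonincreasing and summable.

A \emph{$k$-block} is an interval $(x,x+\ell_k]$ with $x\in\ell_k\ZZ$. For finite $Z$, let $q_Z$ be the projection in $\cA_Z$ onto the orthogonal complement of the vector $\phi_Z$ that defines $\phi|_Z$. A \emph{layer of level $k$} is a family of gates $e^{iG}$, supported on consecutive disjoint intervals of length $\ell_k$. It defines automorphisms $\beta_t(A)=e^{it\sum G}Ae^{-it\sum G}$. Applying the layer to a state $\omega$ gives the state $\omega'$ with $\omega=\omega'\circ\beta_1$. A composition of two layers of each level $1,\dots,k$ enlarges supports by at most $2(\ell_1+\dots+\ell_k)\le3\ell_k$ on each side.

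\subsection{The one-scale construction}

\begin{proposition}\label{prop:scale}
There are pure states $\omega_0=\psi,\omega_1,\omega_2,\dots$ with the following properties for $k\ge1$. The state $\omega_k$ is obtained from $\omega_{k-1}$ by two layers of level $k$, with $\norm G\le57\epsilon_{k-1}$. Moreover,
\[
e_x(\omega_k)\le\epsilon_k\quad\text{for }x\in\ell_k\ZZ,\qquad
\omega_k(q_J)\le4\epsilon_k^2\quad\text{for all $k$-blocks }J .
\]
\end{proposition}

\begin{proof}
We argue by induction. All states below are split, by \eqref{eq:M3} and Lemma~\ref{lem:lambda}.

\emph{First layer.} By \eqref{eq:M3}, $\mu_{\omega_{k-1}}(8\ell_{k-1})\le\mu_\psi(\ell_{k-1})$. At each $x\in\ell_k\ZZ$ we have $e_x(\omega_{k-1})\le\epsilon_{k-1}$ and $\lambda_x(\omega_{k-1})\ge\lambda_*$. Apply Proposition~\ref{prop:cut} at each such $x$, with $\ell=8\ell_{k-1}=\ell_k/4$. Then $m\le\epsilon_k/33$. We obtain gates on the disjoint intervals $(x-\ell_k/2,x+\ell_k/2]$, with $\norm{G_x}\le2\epsilon_{k-1}$.

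Let $\omega'$, with GNS vector $\Omega'$, be the result of applying all these gates. The gates other than $e^{iG_x}$ form an automorphism that is a tensor product across the cut at $x$. They therefore leave the Schmidt spectrum at $x$ unchanged, and $e_x(\omega')\le\epsilon_k$.

\emph{Second layer.} Let $J=(x,y]$ be a $k$-block. Let $P$ and $Q$ project onto leading Schmidt vectors of $\Omega'$ in $\cH_{\le x}$ and $\cH_{>y}$. The vector $PQ\Omega'$ is within $2\epsilon_k$ of $\Omega'$, and it is a product over the three regions. So there is a unit vector $u\in\cH_J$ whose projection $P_u$ satisfies
\[
\norm{(1-P_u)\Omega'}\le2\epsilon_k,\qquad \norm{P_u\Omega'}\ge\tfrac12 .
\]

For $k\ge2$, the block $J$ consists of $32$ blocks $J'$ of the previous level, and $q_J\le\sum_{J'}q_{J'}$. Hence $\omega_{k-1}(q_J)^{1/2}\le12\epsilon_{k-1}$. For $k=1$ this bound is trivial. Only two gates of the first layer meet $J$, so $\norm{q_J\Omega'}\le16\epsilon_{k-1}$. Consequently,
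\[
\tfrac12\norm{q_Ju}\le\norm{q_JP_u\Omega'}\le18\epsilon_{k-1}.
\]
A rotation in the span of $u$ and $\phi_J$ gives $G_J\in\cA_J$ with $e^{iG_J}u\in\mathbb C\phi_J$ and $\norm{G_J}\le\frac\pi2\norm{q_Ju}\le57\epsilon_{k-1}$.

Apply these gates on all $k$-blocks to obtain $\omega_k$. They do not change the defects on $\ell_k\ZZ$, and $\omega_k(q_J)=\omega'(1-P_u)\le4\epsilon_k^2$.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Number the layers consecutively, with automorphisms $\beta^1_t,\beta^2_t,\dots$. We run them simultaneously, by setting $\alpha^n_t=\beta^n_t\circ\dots\circ\beta^1_t$ and $\alpha_t^0=\mathrm{id}$. Then $\psi=\omega_k\circ\alpha_1^{2k}$. For $A\in\loc$,
\[
\frac d{dt}\alpha^n_t(A)=\alpha^n_t\Big(\sum_{j\le n}\ \sum_{G\text{ in layer }j}i\big[(\alpha_t^{j-1})^{-1}(G),A\big]\Big).
\]
Each gate is conjugated only by earlier layers. A gate of level $k$ on an interval $Y$ therefore contributes a term of norm at most $57\epsilon_{k-1}$, supported in $Y_{3\ell_k}$.

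Distribute this term evenly over the $\ell_k^2$ intervals obtained by moving each endpoint of $Y_{3\ell_k}$ outwards by $0,\dots,\ell_k-1$ sites. Doing this for all gates defines $\Xi(t)$. These intervals have lengths in $[7\ell_k,9\ell_k)$, and each receives at most one contribution from each of the two layers of level $k$. Hence $\norm{\Xi_I(t)}\le114\,\epsilon_{k-1}\ell_k^{-2}$ for such $I$. For $k\ge2$ this is \eqref{eq:generator}, with $c=10^{-4}$. It also shows that $\Xi$ is summable, because $\sum_k\epsilon_k<\infty$.

Let $A$ be local, and let layer $n$ have a sufficiently large level $k$. Then $\alpha_t^{n-1}(A)$ is supported in an interval of length $7\ell_k$, which meets at most eight gates of layer $n$. So
\[
\norm{\alpha^n_t(A)-\alpha^{n-1}_t(A)}\le C\epsilon_{k-1}\norm A .
\]
Thus $\alpha_t^n$ converges pointwise to a $*$-endomorphism $\alpha_t$. Passing to the limit in the integrated equation shows that $\alpha_t$ solves \eqref{eq:heis}. So $\alpha=\alpha_1$ is the LGA generated by $\Xi$.

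Finally, for large $k$ the observable $\alpha_1^{2k}(A)$ is supported in a union $Z$ of eight $k$-blocks. On it we have
\[
\norm{\omega_k|_Z-\phi|_Z}\le2\omega_k(q_Z)^{1/2}\le C\epsilon_k .
\]
Therefore $\psi(A)=\lim_k\omega_k(\alpha_1^{2k}(A))=\phi(\alpha(A))$.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A Dini interaction has a regular majorant with $\sum_kF(2^k)<\infty$. By Theorem~\ref{thm:mu}, Theorem~\ref{thm:global} applies. Its generator is constructed from $\psi$ and $\phi$ alone. Inserting $\mu_\psi(\ell)\le C\ell^{2-\nu}$ or $\mu_\psi(\ell)\le Ce^{-c\ell}$ in \eqref{eq:generator} gives items 1 and 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
The SRE property follows from Theorems~\ref{thm:mupair} and~\ref{thm:global}. It remains to check \eqref{eq:trace} in the two stated cases. For arbitrary couplings, comparison with the Hilbert--Schmidt norm gives $\norm J_1\le\sqrt R\,\norm J_2\le CR^{3/2-\nu}$. For a pure power law, write
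\[
(y-x)^{-\nu}=\Gamma(\nu)^{-1}\int_0^\infty t^{\nu-1}e^{-t(y-x)}\,dt .
\]
The matrix $(e^{-t(y-x)})_{x\in X,y\in Y}$ has rank one and trace norm at most $Re^{-tR}$. Hence $\norm J_1\le|g|R^{1-\nu}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Theorem~\ref{thm:mu} gives (a)$\Rightarrow$(c), Theorem~\ref{thm:global} gives (c)$\Rightarrow$(d), and \eqref{eq:M2} gives (c)$\Rightarrow$(b). The implication (b)$\Rightarrow$(c) is proved in Appendix~\ref{app:cluster}.

For (d)$\Rightarrow$(a), we use the usual parent Hamiltonian. Let $\psi=\phi\circ\alpha$ and $h_x=\alpha^{-1}(q_{\{x\}})$. By Lemma~\ref{lem:LR} and \eqref{eq:cond}, $\EE_{[x-r,x+r]}h_x$ converges to $h_x$ exponentially fast in $r$. The successive differences define an exponentially quasi-local $\Phi$ with $\delta_\Phi=\sum_xi[h_x,\cdot\,]$. Since $h_x\Omega=0$,
\[
-i\psi(A^*\delta_\Phi(A))=\sum_x\phi\big(\alpha(A)^*q_{\{x\}}\alpha(A)\big)\ge\psi(A^*A)-|\psi(A)|^2 .\qedhere
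\]
\end{proof}

\appendix

\section{Lieb--Robinson bounds}\label{app:LR}

\begin{proof}[Proof of Lemma~\ref{lem:LR}]
It suffices to work in finite volume. The standard iteration \cite[Section 3]{NSY} gives
\[
\norm{[\tau_t(A),B]}\le2\norm A\norm B\sum_{n\ge1}\frac{(2|t|)^n}{n!}\sum_{I_1,\dots,I_n}\prod_{j=1}^n\norm{\Phi_{I_j}} .
\]
Here the support of each term meets both the previous support and its complement, starting from $Y$, and the last support meets $(Y_r)^c$. In particular $\sum_j(|I_j|-1)>r$. For time-dependent interactions, the products are replaced by their time-ordered averages, and the estimates below are unchanged.

In items 1 and 2 we take the intervals themselves as supports. Each $I_j$ then contains an endpoint of its predecessor. Some $I_j$ has length at least $r/n$, so the inner sum is at most $n2^nf_\Phi(0)^{n-1}f_\Phi(r/n)$. Regularity of $F$ gives the bound $CF(r)$ for $|t|\le1$.

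For $|t|>1$, put $m=\lceil|t|\rceil$. Define $A_0=A$ and $A_j=\EE_{Y_{jr/m}}\tau_{t/m}(A_{j-1})$. By \eqref{eq:cond} and the short-time bound, $\norm{\tau_t(A)-A_m}\le CmF(r/m)\norm A$. Since $A_m$ commutes with $B$, item 1 follows.

For item 2, insert the factor $e^{-cr}\prod_je^{c|I_j|}\ge1$ with $c$ small. The inner sum is then at most $C^ne^{-cr}$. For item 3, use the supports $S_I$, which have at most $r_0$ sites, and insert $(1+r)^{-\eta}\prod_j|I_j|^\eta\ge1$. The inner sum is then at most $|Y|C^n(1+r)^{-\eta}$.
\end{proof}

We also justify the statement after \eqref{eq:heis}. Let $\alpha^N_{t',t}$ be the evolution in the volume $[-N,N]$, and let $W_N(t')$ be the sum of the terms that cross its boundary. For any solution $\alpha_t$ and any $A\in\cA_{[-N,N]}$, differentiating $\alpha_{t'}(\alpha^N_{t',t}(A))$ gives
\[
\norm{\alpha_t(A)-\alpha^N_{0,t}(A)}\le\int_0^t\norm{[W_N(t'),\alpha^N_{t',t}(A)]}\,dt' .
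\]
For fixed $A$, the right side tends to zero. The terms longer than $N/2$ are controlled by summability, and the others by item 1. This proves uniqueness. The same estimate compares two finite volumes, and it applies to the inverse evolutions. So the finite-volume limit exists and is an automorphism. It solves \eqref{eq:heis} because the derivations converge on $\loc$.

\section{Exponential clustering}\label{app:cluster}

We prove (b)$\Rightarrow$(c) in Theorem~\ref{thm:equiv}. That exponential clustering implies an area law is due to Brand\~ao and Horodecki \cite{BH}, see also \cite{Cho}. We follow their idea of finding a scale at which the entropy saturates, and give a direct proof on the infinite chain.

Put $\varepsilon(\ell)=Ke^{-k\ell}$. By Kaplansky's density theorem, (b) extends to $B\in\cA_{(I_\ell)^c}''$. For finite $Z$, let $\rho_Z$ be the density matrix of $\psi|_Z$. Let $\lambda(Z)$ be its largest eigenvalue and $S(Z)$ its entropy.

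\begin{lemma}\label{lem:cluster}
Let $A$ be a finite interval and $B=A_\ell\setminus A$. With $\mathcal I=S(A)+S(B)-S(A\cup B)$,
\[
\lambda(A)\ge\max\{e^{-\mathcal I},\lambda(B)\}-\varepsilon(\ell).
\]
\end{lemma}

\begin{proof}
Let $\sigma_A,\sigma_B$ be density matrices, and let $\mathsf F$ be the fidelity of $\rho_{A\cup B}$ and $\sigma_A\otimes\sigma_B$. Purify them by $\xi=\sum_j\sqrt{s_j}\,e_j\otimes f_j\in\cH_A\otimes\cK_1$ and $\zeta\in\cH_B\otimes\cK_2$. Here $(e_j)$ and $(f_j)$ are orthonormal bases and $\dim\cK_2=\infty$. Uhlmann's theorem gives an isometry $W:\cH_{(A_\ell)^c}\to\cK_1\otimes\cK_2$ with $|\langle\xi\otimes\zeta,W\Omega\rangle|^2=\mathsf F$.

Put $E_j=\kb{e_j}{e_j}$ and $Q_j=W^*\kb{f_j}{f_j}W$. The $Q_j$ are positive and sum to $1$. Since $\sum_jE_j\otimes\kb{f_j}{f_j}\ge\kb\xi\xi$, we have $\sum_j\psi(E_jQ_j)\ge\mathsf F$. For independent uniform signs $z_j$, both $\sum_jz_jE_j$ and $\sum_jz_jQ_j$ are contractions. Averaging their covariance over the signs gives
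\[
\varepsilon(\ell)\ge\sum_j\big(\psi(E_jQ_j)-\psi(E_j)\psi(Q_j)\big)\ge\mathsf F-\lambda(A).
\]

For $\sigma_A=\rho_A$ and $\sigma_B=\rho_B$ we have $\mathsf F\ge e^{-\mathcal I}$, because $-\log\mathsf F$ is at most the relative entropy \cite{ML}. If instead $\sigma_B$ is a leading rank-one eigenprojection of $\rho_B$, and $\sigma_A$ is the state conditioned on it, then $\mathsf F=\lambda(B)$.
\end{proof}

\paragraph{A uniform bound on $\lambda(I)$.}
Choose an integer $n$ with $\eta:=6(\log d)/n\le k/4$. Choose an integer $\ell_0$ such that $\varepsilon(\ell)\le\frac1{16}e^{-2\eta\ell}$ for $\ell\ge\ell_0$, and put $N=3^n\ell_0$. Intervals with $|I|\le3N$ have $\lambda(I)\ge d^{-3N}$.

For a longer interval $I$, let $J_1$ and $J_2$ be its first and last $N$ sites. For $0\le j\le n$, partition both into blocks of length $3^j\ell_0$, and let $s_j$ be the sum of the entropies of all these blocks. By subadditivity, $2N\log d\ge s_0\ge\dots\ge s_n\ge0$. So $s_j-s_{j+1}\le2N(\log d)/n$ for some $j<n$. Put $\ell=3^j\ell_0$.

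Each $J_i$ consists of $N/(3\ell)$ triples of blocks. Hence it contains a triple $B',A_i,B''$ with
\[
S(B')+S(A_i)+S(B'')-S(B'\cup A_i\cup B'')\le\eta\ell .
\]
Lemma~\ref{lem:cluster} gives $\lambda(A_i)\ge\frac12e^{-\eta\ell}$. Applying (b) to leading eigenprojections on $A_1$ and $A_2$ gives $\lambda(A_1\cup A_2)\ge\frac14e^{-2\eta\ell}-\varepsilon(\ell)$. Now apply Lemma~\ref{lem:cluster} to the interval $A$ between $A_1$ and $A_2$. It yields $\lambda(A)\ge\frac18e^{-2\eta N}$. Since $I\setminus A$ has at most $2N$ sites, $\lambda(I)\ge d^{-2N}\lambda(A)$. Thus $\lambda(I)\ge c$ for all finite intervals.

\paragraph{Decay of mutual correlations.}
Let $r\ge0$ be an integer. Let $v\otimes v'$ be a leading Schmidt pair of $\Omega$ for $I_r$ and its complement. Applying (b) with $B=\kb{v'}{v'}$ gives $\norm{v|_I-\psi|_I}\le C\varepsilon(r)$. The support projection $P\in\cA_I$ of $v|_I$ has rank at most $d^{2r}$, and so $\psi(1-P)\le C\varepsilon(r)$.

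Put $D=(I_\ell)^c$. For a contraction $O\in\cA_{I\cup D}$, the operator $POP$ is a sum of at most $d^{4r}$ products of contractions in $\cA_I$ and $\cA_D$. Hence
\[
\norm{\psi|_{I\cup D}-\psi|_I\otimes\psi|_D}\le C\sqrt{\varepsilon(r)}+d^{4r}\varepsilon(\ell).
\]
With $r=\lfloor c'\ell\rfloor$ and $c'>0$ small, this is at most $Ce^{-c\ell}$. Letting $I$ increase to a half-line proves (c). \qed

\section{Sharpness}\label{app:sharp}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Take qubits, with Pauli matrices $\sigma^1,\sigma^2$, and let $q_x=\kb11$ at site $x$. For $k\ge1$ put
\[
x_k=4^k,\qquad y_k=4^k+2^k,\qquad \theta_k=\tfrac\pi4\,2^{-k(\nu-2)},\qquad
U_k=e^{-i\theta_k\sigma^1_{x_k}\sigma^2_{y_k}} .
\]
Conjugate the Hamiltonian $\sum_xq_x$ by all the $U_k$. The result has a gapped ground state $\psi$ with gap $1$. In this state the pair $(x_k,y_k)$ has the vector $\cos\theta_k|00\rangle+\sin\theta_k|11\rangle$, and all other spins are in $|0\rangle$.

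The new Hamiltonian differs from $\sum_xq_x$ by one term of norm at most $4\theta_k$ on each pair. Distribute this term evenly over the $4^k$ intervals obtained by moving each endpoint of $[x_k,y_k]$ outwards by $0,\dots,2^k-1$ sites. These intervals have lengths in $(2^k,3\cdot2^k)$, so each interval receives at most two contributions. This gives $\norm{\Phi_I}\le C|I|^{-\nu}$. The derivation is well defined even for $\nu=2$, since a local observable commutes with all but finitely many terms.

The covariance of $\sigma^1_{x_k}$ and $\sigma^1_{y_k}$ in $\psi$ is $\sin2\theta_k$. Suppose that $\psi=\phi\circ\alpha$, and let $F$ be a regular majorant of the generator. By Lemma~\ref{lem:LR} and \eqref{eq:cond}, $\alpha(\sigma^1_{x_k})$ and $\alpha(\sigma^1_{y_k})$ are within $CF(2^k)$ of contractions with disjoint supports. Since $\phi$ is a product state,
\[
\sin2\theta_k\le CF(2^k).
\]
For $\nu=2$ the left side equals $1$, which contradicts $F\to0$. For $\nu>2$ the inequality excludes $F(r)=C(1+r)^{2-\nu'}$ with $\nu'>\nu$.
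\end{proof}

\end{document}
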